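# Manin's conjecture for all split spherical varieties of semisimple rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Batyrev–Manin asymptotic formula, in its thin-set form, for every smooth projective split spherical variety of type T or N, over every number field and for every big line bundle. For anticanonical heights the leading constant is Peyre's. For Hölder metrics we obtain all lower-order logarithmic terms and a power-saving error term.

## 1. Introduction

Let $k$ be a number field and $G=\mathrm{SL}_2\times\mathbb G_m^r$ with $r\ge0$. Let $G_0\subset G$ be the graph of a homomorphism to $\mathbb G_m^r$ from the diagonal torus of $\mathrm{SL}_2$ (*type T*) or from its normalizer (*type N*). A *split spherical variety of type T or N* is a normal $G$-variety over $k$ with an open orbit $U\cong G/G_0$. Over $\bar k$, every spherical variety of semisimple rank one is of this form or is toric [BBDG1, §1.2].

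In type T put $U^*=U(k)$. In type N, $U$ maps to the space of unordered pairs of distinct points of $\mathbb P^1$, and $U^*$ is the set of points of $U(k)$ whose pair does not consist of $k$-rational points. The complement of $U^*$ is thin. In general a thin set must be removed [BBDG2].

Let $X$ be smooth and projective, with canonical class $K$. Let $L$ be a big $\mathbb Q$-line bundle with a continuous adelic metric and height $H$. Put
$$a=\min\{t: tL+K\in\operatorname{Eff}X\},\qquad E=aL+K,\qquad \mathcal N(B)=\#\{\mathbf x\in U^*:H(\mathbf x)\le B\}.$$
Let $b$ be the codimension of the smallest face of $\operatorname{Eff}X$ containing $E$. The conjectures of [BM, P1, BT2] predict $\mathcal N(B)\sim cB^a(\log B)^{b-1}$.

### Previous results

- Derenthal and Gagliardi [DG] treated two families of singular threefolds of type T. For the threefold $ad-bc=z^3$ in $\mathbb P(1,2,1,2,1)$ they obtained $cB\log B+O(B)$. For the others they obtained $cB^a+O(B^{1+\epsilon})$ or better, with $a>1$ and with $c$ a sum over fibres.
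- Blomer, Brüdern, Derenthal and Gagliardi [BBDG1] gave a criterion in type T whose hypotheses must be checked case by case. They applied it to four smooth Fano threefolds, four varieties of higher dimension and one singular threefold.
- The same authors [BBDG2] treated three Fano threefolds of type N, completing the list of types of smooth spherical Fano threefolds.

These results are over $\mathbb Q$ and concern particular anticanonical heights. The asymptotic formulas in [BBDG1, BBDG2] have relative error $o(1)$. Over general number fields, the conjecture is known for flag varieties [FMT], toric varieties [BT1] and compactifications of vector groups [CT2]. These classes contain only special varieties of type T or N.

### The new result

**Theorem 1.** *Let $X$ be any smooth projective split spherical variety of type T or N over any number field. Let $L$ be big, with any continuous adelic metric.*

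1. *We have $\mathcal N(B)\sim cB^a(\log B)^{b-1}$, where $c>0$ is the sum of Tamagawa volumes in (7) below. For each fibre $Y\subset U$ of the Iitaka fibration of $E$, the limit*
$$c_Y=\lim_{B\to\infty}\frac{\#\{\mathbf x\in Y\cap U^*:H(\mathbf x)\le B\}}{B^a(\log B)^{b-1}}$$
*exists, and $c=\sum_Yc_Y$.*
2. *Suppose that $E$ is rigid and that $X^\circ=X\setminus\operatorname{Supp}E$ has torsion-free Picard group. Then $c$ is the Batyrev–Tschinkel constant. In particular, for $L=-K$ we have $a=1$, $b=\operatorname{rk}\operatorname{Pic}X$, and $c$ is Peyre's constant.*
3. *Suppose that the metric is Hölder continuous at the infinite places and locally constant at the finite places. Then for some $\delta>0$ the series $Z(s)=\sum_{\mathbf x\in U^*}H(\mathbf x)^{-s}$ continues meromorphically to $\operatorname{Re}s>a-\delta$, with its only pole at $a$, and*
$$\mathcal N(B)=B^a\mathcal P(\log B)+O(B^{a-\delta})$$
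*for a polynomial $\mathcal P$ of degree $b-1$.*

Singular varieties are covered by passing to an equivariant resolution. So the theorem applies to every spherical variety and height treated in [DG, BBDG1, BBDG2]. For example, on the open orbit of $ad-bc=z^3$ it refines the term $O(B)$ of [DG] to $c'B+O(B^{1-\delta})$. To my knowledge, both the power saving and the extension to number fields are new even for the seven Fano threefolds of [BBDG1, BBDG2].

We do not treat non-split forms. We also do not optimize $\delta$, and we claim no improvement of the explicit exponents that [DG] obtain when $a>1$.

### Method

We count points with all heights prescribed approximately, following Peyre's multi-height viewpoint [P2]; see [Bo] for the toric case. We show that the normalized count is almost constant along any ray that moves only large torsor coordinates. Differentiating along all extremal rays of the dual effective cone then gives an exponentially decaying function. This replaces the case-by-case hypotheses of [BBDG1].

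Several ingredients are borrowed. Measures on torsors come from Salberger [Sa] and Peyre. The extra blow-up appears in [DG]. The Kloosterman sum argument goes back to Estermann. Hecke operators were applied to discriminants with large square factors by Clozel and Ullmo [CU]. The factor $1+\iota$ below is that of Siegel and of Borovoi–Rudnick [BR].

## 2. The universal torsor

We use the following notation.

- **Type T.** $V$ is the space of pairs $q=(x,y)$ of plane vectors, $\Delta(q)=x_1y_2-x_2y_1$, $V^\circ=\{x\ne0,\ y\ne0\}$ and $\mathbb P=\mathbb P^1\times\mathbb P^1$.
- **Type N.** $V$ is the space of binary quadratic forms $q=(q_1,q_2,q_3)$, $\Delta(q)=q_2^2-4q_1q_3$, $V^\circ=V\setminus\{0\}$ and $\mathbb P=\mathbb P^2$.

The affine variety $U$ is a $\mathbb G_m^r$-torsor over $\{\Delta\neq0\}\subset\mathbb P$. Replace $X$ by an equivariant resolution of the closure of the graph of $U\to\mathbb P$, and pull back $L$. This does not change $a$, $b$ or the sections of multiples of $E$ [HTT, §2]. In the rigid case it removes from $X^\circ$ only a set of codimension at least two. So **we assume that $X\to\mathbb P$ is a morphism**.

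Let $D_i$ ($i\in I$) be the geometric components of $X\setminus U$. They are defined over $k$, because invariant valuations are determined by their values on Borel eigenfunctions, and these are defined over $k$ up to scalars. Let $D_x,D_y$, respectively $D_q$, be the pullbacks of the generators of $\operatorname{Pic}\mathbb P$. Together with the $D_i$ they generate the free group $\operatorname{Pic}X=\operatorname{Pic}X_{\bar k}$.

Let $\sum r_iD_i$ be the pullback of $\{\Delta=0\}$. By Brion's theorem [Br, Theorem 4.3.2] (compare [DG, Proposition 2.1]), the Cox ring of $X$ is
$$k[q,(z_i)_{i\in I}]/(\Delta(q)-n(z)),\qquad n(z)=\kappa\prod_iz_i^{r_i},\quad\kappa\in k^\times .$$
We call $x,y$ (respectively $q$) and the individual $z_i$ the *blocks* of variables, and index them by a set $J$. Block $j$ has degree $D_j$. The $D_j$ generate $\operatorname{Eff}X$. Adjunction and the relation give
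$$-K=\sum_{j\in J}D_j,\qquad \sum_i r_iD_i=D_x+D_y\ \ \text{or}\ \ 2D_q. \tag{1}$$
In particular $-K$ is big, so $a>0$.

Let $\pi:\mathcal T\to X$ be the universal torsor, under $A=\operatorname{Hom}(\operatorname{Pic}X,\mathbb G_m)$. It is open in the spectrum of the Cox ring, with complement of codimension at least two.

In type N **some $r_i$ is odd**. Indeed, the divisor $\{q_1=0\}$ in $\pi^{-1}(U)$ is an iterated torus bundle over an open part of a line. So it is geometrically irreducible, and its equation is $q_2^2=n(z)$.

**Lemma 2.** *We have $\mathcal T=\{(q,z)\in V^\circ\times\Omega:\Delta(q)=n(z)\}$, where $\Omega$ is the complement in affine space $\mathbf A^I$ of a union of coordinate subspaces of codimension at least two.*

*Proof.* Work over $\bar k$. Since $X\to\mathbb P$ is a morphism, $\mathcal T$ lies in the hypersurface $\mathcal T'=\{\Delta=n\}\subset V^\circ\times\mathbf A^I$.

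The $G$-action lifts to $\mathcal T$. The torus $A\times\mathbb G_m^r$ acts faithfully, by scaling the blocks, and has dimension $\dim\mathcal T-2=|J|-1$. It is therefore the identity component of the group of block scalings preserving $\mathcal T'$.

Together with $\mathrm{SL}_2$, this torus acts transitively on each stratum of $\mathcal T'$ on which a prescribed set of the $z_i$ vanishes. So $\mathcal T$ is a union of such strata. Since $\mathcal T'\to\mathbf A^I$ is smooth and surjective, the lemma follows. ∎

Let $\mathcal T^*\subset\mathcal T(k)$ be the preimage of $U^*$. It is defined by $\prod z_i\ne0$ and, in type N, by $n(z)\notin k^{\times2}$. By Hilbert 90, $U^*=\mathcal T^*/A(k)$.

## 3. The main estimate

Let $d=[k:\mathbb Q]$. Write $\mathcal O$, $\mathfrak d$ and $\mathbb A$ for the integers, the different and the adeles of $k$. For a prime ideal $\mathfrak p$ put $p=\mathrm N\mathfrak p$. Additive measures are self-dual for the standard character $\psi$ of $\mathbb A/k$.

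Put $\mathfrak a=\operatorname{Hom}(\operatorname{Pic}X,\mathbb R)$, with a norm, and let $\Sigma\subset\mathfrak a$ be the dual of $\operatorname{Eff}X$. For $h\in\mathfrak a$, let $e^h\in A(k_\infty)$ be the element on which each character $D$ takes the real value $e^{\langle D,h\rangle/d}$.

Fix a large finite set $S$ of places. It contains the infinite places and those dividing $2\mathfrak d$, and $\kappa$ is an $S$-unit. A *test function* is
$$\Phi=\Phi_S\otimes\bigotimes_{\mathfrak p\notin S}1_{\mathcal T(\mathcal O_\mathfrak p)},\qquad\Phi_S\in C_c^\infty(\mathcal T(k_S)),$$
where integral points are defined by the description in Lemma 2. Implied constants may depend on $S$, on a compact set containing the support, and on the level at the finite places. We write $\|\Phi\|$ for an archimedean $C^\ell$-norm, with $\ell$ fixed and sufficiently large. Define
$$f_\Phi(h)=e^{\langle K,h\rangle}\sum_{t\in\mathcal T^*}\Phi(e^{-h}t).$$

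Fix $w\in\Sigma\setminus\{0\}$. Call block $j$ *moving* if $\langle D_j,w\rangle>0$, and *frozen* otherwise. Let $\zeta$ run through the frozen parts of the points of $\mathcal T^*$, and let $\mathcal T_\zeta\subset\mathcal T$ be the corresponding fibre.

The fibre $\mathcal T_\zeta$ is smooth. It carries the gauge form $dt''/d(\Delta-n)$, where $t''$ denotes the moving coordinates. If all of $q$ is frozen, then by (1) no moving variable occurs in the equation, and we use $dt''$ instead.

The *even case* is the following: the type is N, $q$ is moving, and $r_i$ is even for every moving $z_i$. In this case
$$m=\kappa\prod_{r_i\text{ odd}}z_i$$
is a non-square constant on $\mathcal T_\zeta$.

For almost all $\mathfrak p$, the volume of $\mathcal T_\zeta(\mathcal O_\mathfrak p)$ is $1+O(p^{-2})$, except in the even case, where it is $1+(\frac m{\mathfrak p})p^{-1}+O(p^{-2})$. This follows from the local formulas (11) and (12) below. The product over primes, ordered by norm, therefore defines a measure $\nu_\zeta$ of full support on $\mathcal T_\zeta(\mathbb A)$.

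Outside the even case put $\mu_\zeta=\nu_\zeta$. In the even case put
$$\mu_\zeta=(1+\iota)\nu_\zeta,\qquad \iota(t)=\prod_v(m,u_v)_v,$$
where $u_v$ is a nonzero value of the form $q$ over $k_v$. The Hilbert symbol does not depend on the choice of $u_v$, since a product of two values is a norm from $k_v(\sqrt m)$. The function $\iota$ is locally constant and equals $1$ at rational points. Hence $\mu_\zeta\ne0$ in all cases.

Define
$$f^w_\Phi(h)=e^{\langle K,h\rangle}\sum_\zeta\int_{\mathcal T_\zeta(\mathbb A)}\Phi(e^{-h}t)\,d\mu_\zeta(t).$$
For each $h$ the sum is finite. By (1), the stabilizer of $\zeta$ in $A$ multiplies the gauge form by the character $-K$. Therefore
$$f_\Phi^w(h+h')=f_\Phi^w(h)\quad\text{if }\langle D_j,h'\rangle=0\text{ for all frozen }j. \tag{2}$$

**Proposition 3.** *For every $\eta>0$ there is $\delta>0$ such that*
$$f_\Phi(h)=f^w_\Phi(h)+O(\|\Phi\|e^{-\delta|h|})$$
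*whenever $\langle D_j,h\rangle\ge\eta|h|$ for all moving $j$.*

No condition is imposed on the frozen blocks. The proof occupies §§5–7. Throughout, $\delta$ and $C$ denote small and large positive constants that may change from line to line.

## 4. Proof of Theorem 1

### 4.1. Boundedness and decay

Let $\mathcal W$ contain one generator of each extremal ray of $\Sigma$, and put $\mathcal D=\prod_{w\in\mathcal W}\partial_w$.

**Lemma 4.** *The function $f_\Phi$ is supported in a region*
$$\langle D_j,h\rangle\ge-C\quad(j\in J), \tag{3}$$
*and it satisfies $f_\Phi\ll\|\Phi\|$ and $\mathcal Df_\Phi(h)\ll\|\Phi\|e^{-\delta|h|}$.*

*Proof.* Each block of a contributing point is a nonzero vector in a fixed lattice. This gives (3).

In that region we can write $h=\sum_{w\in\mathcal W}c_ww+O(1)$ with $c_w\ge0$. Suppose $|h|$ is large, and choose $w$ with $c_w$ maximal. Then Proposition 3 applies to this $w$ on the segment $[h-w,h]$, with a fixed $\eta$. By (2),
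$$f_\Phi(h)=f_\Phi(h-w)+O(\|\Phi\|e^{-\delta|h|}).$$
Repeat this until $h$ is bounded. Each step lowers $\langle-K,h\rangle\asymp|h|$ by at least a fixed amount, so the errors are summable. Hence $f_\Phi\ll\|\Phi\|$.

Next, $\partial_wf_\Phi=f_{\Phi_w}$, where
$$\Phi_w(t)=\frac{d}{du}\Big|_{u=0}e^{u\langle K,w\rangle}\Phi(e^{-uw}t)$$
is again a test function. By (2), $f^w_{\Phi_w}=\partial_wf^w_\Phi=0$. Given $h$, choose $w$ as above and apply $\partial_w$ last in $\mathcal D$. Proposition 3 then gives the decay. ∎

In the region (3) we have $\langle L,h\rangle\ge\delta|h|-C$, because $L$ is big. We also have $\langle E,h\rangle\ge-C$.

### 4.2. Heights

Choose adelic metrics on a basis of $\operatorname{Pic}X$, smooth at the infinite places and locally constant at the finite places. They define a map $\mathbf h:\mathcal T(\mathbb A)\to\mathfrak a$ with
$$\langle D,\mathbf h(st)\rangle=\langle D,\mathbf h(t)\rangle+\log|D(s)|_{\mathbb A}\qquad(s\in A(\mathbb A)).$$
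On rational points $\mathbf h$ descends to $X(k)$, and $e^{\langle D,\mathbf h\rangle}$ is a height for $D$. In the same way, the given metric on $L$ extends $H$ to a function $\prod_vH_v$ on $\mathcal T(\mathbb A)$. For large $S$, the difference $\log H-\langle L,\mathbf h\rangle$ is a continuous function on $X(k_S)$.

Since $X(\mathbb A)$ and the norm-one idele class group are compact, $\mathbf h$ is proper on $\mathcal T(\mathbb A)/A(k)$. So for large $S$ there is a test function $\beta\ge0$ with $\sum_{s\in A(k)}\beta(st)>0$ whenever $|\mathbf h(t)|\le2$.

Let $\omega$ be smooth on $\mathfrak a$ and supported in the unit ball, and let $\varphi$ be smooth on $X(k_S)$. Put
$$\Phi(t)=\omega(\mathbf h(t))\,\varphi(\pi t)\,\frac{\beta(t)}{\sum_{s\in A(k)}\beta(st)}. \tag{4}$$
On the support of $\beta$ only $S$-units $s$ contribute to the denominator, so this is a test function. We have
$$f_\Phi(h)=f_{\omega,\varphi}(h):=e^{\langle K,h\rangle}\sum_{\mathbf x\in U^*}\omega(\mathbf h(\mathbf x)-h)\varphi(\mathbf x).$$

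### 4.3. Proof of part 1

Let $\Sigma_1=\Sigma\cap E^\perp$ and let $\mathfrak a_1$ be its span, which has dimension $b$. Take $w$ in the relative interior of $\Sigma_1$. The frozen $D_j$ then generate the smallest face containing $E$. They span $\mathfrak a_1^\perp$, and $E$ is a strictly positive combination of them. Put
$$\Lambda=\operatorname{Pic}X/\langle D_j:j\text{ frozen}\rangle,\qquad A_1=\operatorname{Hom}(\Lambda/\Lambda_{\rm tors},\mathbb G_m),\qquad\Gamma=\operatorname{Hom}(\Lambda_{\rm tors},k^\times).$$
Normalize Lebesgue measure on $\mathfrak a_1$ by the cocharacter lattice of $A_1$, and put
$$\alpha=\frac1{(b-1)!}\int_{\Sigma_1}e^{-\langle L,h\rangle}\,dh.$$

On $A_1$ we have $aL=-K$. So $H^{-a}\mu_\zeta$ is invariant under $A_1(k)e^{\mathfrak a_1}$, and we define
$$\tau_\zeta=\int_{\mathcal T_\zeta(\mathbb A)/A_1(k)e^{\mathfrak a_1}}H^{-a}\,d\mu_\zeta>0 .$$
This is a Tamagawa volume of $X_\zeta=\mathcal T_\zeta/A_1$. Indeed, dividing $H_v^{-a}\nu_{\zeta,v}$ by the gauge measure of $A_1(k_v)$ gives Peyre's local measure $\tau_v$ on $X_\zeta(k_v)$, for the anticanonical metric induced by $aL$. Split tori have Tamagawa number one. Outside the even case we therefore have
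$$\tau_\zeta=\varrho_k^{\,b}\prod_{v\mid\infty}\tau_v(X_\zeta(k_v))\prod_{\mathfrak p}(1-p^{-1})^b\,\tau_\mathfrak p(X_\zeta(k_\mathfrak p)), \tag{5}$$
where $\varrho_k$ is the residue at $1$ of the Dedekind zeta function.

Fix $\epsilon>0$. Adding to $\mathbf h$ a smooth function on $X(k_S)$, we may assume $|\log H-\langle L,\mathbf h\rangle|\le\epsilon$. In (4) take $\varphi=1$, and take $\omega\ge0$ of integral one, supported where $|\langle L,\cdot\rangle|\le\epsilon$. Then
$$\mathcal N(e^{-2\epsilon}B)\le\int_{\langle L,h\rangle\le\log B}e^{\langle-K,h\rangle}f_\Phi(h)\,dh\le\mathcal N(e^{2\epsilon}B). \tag{6}$$

Choose a complement $\mathfrak a_0\subset\ker L$ to $\mathfrak a_1$. Write $h=h_0+uh_1$ with $h_0\in\mathfrak a_0$, $h_1\in\mathfrak a_1$ and $\langle L,h_1\rangle=1$. Up to $O(1)$, the integral in (6) equals
$$\int_1^{\log B}e^{au}u^{b-1}\left(\iint e^{-\langle E,h_0\rangle}f_\Phi(h_0+uh_1)\,dh_0\,dh_1\right)du.$$
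Here the set of $h_1\in\Sigma_1$ has measure $\alpha$.

On the support of the integrand, (3) gives $|h_1|\ll1$ and $\langle E,h_0\rangle\ge\delta|h_0|-C$. Since $f_\Phi$ is bounded, dominated convergence applies to the inner integral as $u\to\infty$.

If $h_1\notin\Sigma_1$, the integrand eventually vanishes by (3). If $h_1$ lies in the relative interior of $\Sigma_1$, then $f_\Phi(h_0+uh_1)\to f^w_\Phi(h_0)$ by Proposition 3 and (2). Since $E=K$ on $\mathfrak a_0$, the inner integral tends to $\alpha\,\Xi$, where
$$\Xi=\sum_\zeta\int_{\mathfrak a_0}\int\Phi(e^{-h_0}t)\,d\mu_\zeta(t)\,dh_0<\infty.$$

On the support of this integrand $|\log H(t)|\le2\epsilon$, so inserting $H(t)^{-a}$ changes $\Xi$ by a factor $e^{O(\epsilon)}$. We then unfold, using three facts.

- For every $t$ we have $\int_\mathfrak a\sum_{s\in A(k)}\Phi(e^{-h}st)\,dh=1$.
- $A(k)$ permutes the measures $\mu_\zeta$, by the product formula and Hilbert reciprocity.
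- The stabilizer of $\zeta$ in $A(k)$ contains $A_1(k)$ with index $|\Gamma|$.

This gives $\Xi=e^{O(\epsilon)}|\Gamma|^{-1}\sum_{\zeta\bmod A(k)}\tau_\zeta$. Letting $\epsilon\to0$ in (6) proves the asymptotic formula, with
$$c=\frac{\alpha}{a\,|\Gamma|}\sum_{\zeta\bmod A(k)}\tau_\zeta\in(0,\infty). \tag{7}$$

Sections of multiples of $E$ are polynomials in the frozen variables. Their base locus is $G$-stable, so it misses $U$. Hence the preimage in $\mathcal T^*$ of an Iitaka fibre $Y$ is a union of sets $\mathcal T_\zeta\cap\mathcal T^*$.

For fixed $h_0$, only finitely many $\zeta$ contribute to $f_\Phi(h_0+uh_1)$, independently of $u$. We can select those over $Y$ by multiplying $\Phi$ by a smooth function of the archimedean frozen coordinates. The same argument, with the same majorant, shows that $c_Y$ exists and equals the part of (7) lying over $Y$. This proves part 1.

### 4.4. Proof of part 2

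If $E$ is rigid, then all frozen blocks are among the $z_i$, and their classes are linearly independent. Thus $X^\circ$ is the complement of the frozen $D_i$, and $\operatorname{Pic}X^\circ=\Lambda$.

If $\Lambda$ is also torsion-free, the frozen $D_i$ are part of a basis of $\operatorname{Pic}X$. Then $\Gamma=1$, the $\zeta$ form a single $A(k)$-orbit, and $X_\zeta\cong X^\circ$.

The even case cannot occur. If it did, (1) would give $\sum_{i\text{ frozen}}r_iD_i\in2\operatorname{Pic}X$. Then every $r_i$ would be even, contrary to §2.

So $c=\alpha\tau_\zeta/a$, where $\tau_\zeta$ is the Euler product (5) for $X^\circ$ and $\Sigma_1$ is the dual of the effective cone of $X^\circ$. This is the constant of [BT2], whose cohomological factor is $1$ because the Galois action on $\Lambda$ is trivial. For the anticanonical bundle of the original variety we have $E=0$, and the constant is that of [P1].

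### 4.5. Proof of part 3

First we extend the decay in Lemma 4 to Hölder functions $\varphi$. By Lemma 4,
$$\#\{\mathbf x\in U^*:|\mathbf h(\mathbf x)-h|\le1\}\ll e^{\langle-K,h\rangle}.$$
Hence $\mathcal Df_{\omega,\varphi}\ll\|\omega\|\sup|\varphi|$ for every bounded $\varphi$.

Let $\varphi$ have Hölder exponent $\theta$ and Hölder norm $\|\varphi\|_\theta$. Mollify it at scale $\rho$, apply Lemma 4 to the smooth part, and apply the last bound to the remainder. This gives
$$\mathcal Df_{\omega,\varphi}(h)\ll\|\omega\|\|\varphi\|_\theta(\rho^\theta+\rho^{-C}e^{-\delta|h|}).$$
Choosing $\rho$ to be a small power of $e^{-|h|}$, we obtain
$$\mathcal Df_{\omega,\varphi}(h)\ll\|\omega\|\|\varphi\|_\theta\, e^{-\delta|h|}. \tag{8}$$

Now fix $\omega$ of integral one, and put
$$\omega_s=\omega e^{-s\langle L,\cdot\rangle},\qquad\varphi_s=H^{-s}e^{s\langle L,\mathbf h\rangle}.$$
Their norms grow polynomially in $s$ on vertical strips. For $\operatorname{Re}s>a$ we have
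$$Z(s)=\int_\mathfrak a e^{-\langle sL+K,h\rangle}f_{\omega_s,\varphi_s}(h)\,dh.$$
Integration by parts gives
$$Z(s)\prod_{w\in\mathcal W}\langle sL+K,w\rangle=\int_\mathfrak ae^{-\langle E,h\rangle-(s-a)\langle L,h\rangle}\,\mathcal Df_{\omega_s,\varphi_s}(h)\,dh .$$

By (3) and (8), the right side is holomorphic for $\operatorname{Re}s>a-\delta$, with polynomial growth on vertical strips. The product on the left vanishes only at the real points $a-\langle E,w\rangle/\langle L,w\rangle\le a$. After shrinking $\delta$, the only possible pole of $Z$ is at $a$.

For a Dirichlet series with nonnegative coefficients and these properties, Landau's Tauberian theorem [CT1, Appendix A] gives $\mathcal N(B)=B^a\mathcal P(\log B)+O(B^{a-\delta'})$ for some $\delta'>0$. Part 1 shows that $\deg\mathcal P=b-1$. ∎

## 5. Proposition 3: preliminaries

Put $M=e^{|h|}$ and $P_j=e^{\langle D_j,h\rangle}$. We may assume $1\ll P_j\le M^C$ for all $j$, since otherwise both sides of the proposition vanish. For moving $j$ we have $P_j\ge M^\eta$. By (1), we must evaluate $\sum_t\Phi(e^{-h}t)$ with error $O(M^{-\delta}\prod_jP_j)$.

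Let $|\cdot|$ denote the maximum over coordinates and archimedean embeddings. A nonzero element of a fractional ideal $\mathfrak b$ has size at least $\mathrm N\mathfrak b^{1/d}$. A packing argument therefore gives, for all $Y>0$,
$$\#\{\xi\in\mathfrak b^{\oplus\ell}\setminus\{0\}:|\xi|\le Y^{1/d}\}\ll(Y/\mathrm N\mathfrak b)^\ell. \tag{9}$$
We also use the *divisor bound*: a nonzero element of $\mathcal O$ of size at most $M^C$ has $O(M^\epsilon)$ divisors in $\mathcal O$ of size at most $M^C$. Units contribute only a power of $\log M$.

**Lemma 5.** *Consider finitely many blocks $\xi_j\in(k_\infty\times\widehat{\mathcal O})^{\ell_j}$ with scales $P_j\gg1$, and a function*
$$g(\xi)=g_\infty\big((P_j^{-1/d}\xi_j)_j\big)\,g_0(\xi)\prod_{\mathfrak p\notin S}g_\mathfrak p(\xi).$$
*Assume that $g_\infty$ is smooth with support in a fixed compact set, that $g_0\ll1$ has period $\mathfrak m$, and that $g_\mathfrak p$ has period $\mathfrak p$ and satisfies*
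$$g_\mathfrak p(\xi)-1\ll p^{-2}\prod_{j:\ \mathfrak p\mid\xi_j}p^{\ell_j}.$$
*Split the blocks as $\xi=(\xi',\xi'')$, where $P_j\ge P_*\ge1$ for the blocks of $\xi''$. Then*
$$\sum_{\xi'}\Big|\sum_{\xi''}g(\xi)-\int g(\xi)\,d\xi''\Big|\ll\|g_\infty\|_{C^1}\,\mathrm N\mathfrak m^C\,P_*^{-\delta}\prod_jP_j^{\ell_j},$$
*where the sums run over integral points with all blocks nonzero.*

*Proof.* Write $\prod g_\mathfrak p=\sum_\mathfrak lg'_\mathfrak l$, where $\mathfrak l$ is squarefree and prime to $S$, and $g'_\mathfrak l=\prod_{\mathfrak p\mid\mathfrak l}(g_\mathfrak p-1)$. Then
$$g'_\mathfrak l\ll\mathrm N\mathfrak l^{-2+\epsilon}\prod_j\mathrm N(\mathfrak l,\xi_j)^{\ell_j}.$$
Both the integral and, by (9), the sum of $\mathrm N(\mathfrak l,\xi_j)^{\ell_j}$ over $|\xi_j|\ll P_j^{1/d}$ are $O(\mathrm N\mathfrak l^\epsilon P_j^{\ell_j})$. So the terms with $\mathrm N\mathfrak l>Q$ contribute $O(Q^{-1/2}\|g_\infty\|_{C^1}\prod P_j^{\ell_j})$.

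For the other terms, split $\xi''$ into classes modulo the integer $\mathrm N(\mathfrak{ml})$ and compare Riemann sums with integrals. The total relative error is $O((Q\,\mathrm N\mathfrak m)^CP_*^{-1/d})$. Take $Q$ to be a small power of $P_*$. ∎

**Reductions.** Rescaling $q$ and $z$ by $S$-units, we may assume that $\kappa\in\mathcal O$ and that the finite part of $\Phi$ is supported on integral points. This preserves the global measures and $\iota$.

Extend $\Phi_S$ smoothly to $V^\circ(k_S)\times\Omega(k_S)$. Apply a fine partition of unity, and expand each piece in a Fourier series at the infinite places. At the cost of raising the order of $\|\Phi\|$, this reduces us to
$$\Phi(q,z)=\phi(q)\vartheta(z),\qquad\|\phi\|,\|\vartheta\|\le1,$$
where each factor is a product of an archimedean and a finite part. For $\mathfrak p\notin S$ we have $\phi_\mathfrak p=1_{V^\circ(\mathcal O_\mathfrak p)}$ and $\vartheta_\mathfrak p=1_{\Omega(\mathcal O_\mathfrak p)}$.

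Since the supports are small, a substitution from $\mathrm{SL}_2(\mathbb Z)$ also arranges the following on the support of $\phi_S$.

- In type T, $x_2$ and $y_2$ lie in a compact subset of $k_S^\times$.
- In type N, $q_1$ lies in a single square class of $k_S^\times$.

By Lemma 2, $\vartheta_\mathfrak p(z)$ depends only on which $z_i$ are divisible by $\mathfrak p$. It equals $1$ if at most one of them is. So $\vartheta_\mathfrak p$ satisfies the hypothesis of Lemma 5.

Write $\phi_h(q)=\phi(e^{-h}q)$, and define $\vartheta_h$ similarly. The sum to be evaluated is
$$\sum_z\vartheta_h(z)R(n(z)),\qquad R(n)=\sum_{q\in V(k),\ \Delta(q)=n}\phi_h(q), \tag{10}$$
where all $z_i\ne0$ and, in type N, $n(z)$ is a non-square.

The divisor bound gives $R(n)\ll M^\epsilon P_xP_y$ in type T for $n\ne0$. It gives $R(n)\ll M^\epsilon P_q$ in type N for non-square $n$.

If all of $q$ is frozen, then $R(n(z))$ depends only on the frozen variables. These bounds and Lemma 5, applied to $\vartheta_h$, prove the proposition in that case.

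## 6. Proposition 3: type T

By symmetry assume that $y$ is moving. The solutions of $\Delta(x,y)=n$ are $y=(-n/x_2,0)+ux$ with $u\in k$, and $du$ is the gauge form on this line. Poisson summation gives
$$R(n)=\sum_x\sum_{\xi\in k}\widehat\phi(x,n;\xi),\qquad \widehat\phi(x,n;\xi)=\int_\mathbb A\phi_h\big(x,(-n/x_2,0)+ux\big)\psi(\xi u)\,du .$$
Let $\mathfrak c$ be the prime-to-$S$ part of $x_2$. By our assumption on the support, $\mathrm N\mathfrak c\asymp P_x$.

**Places outside $S$.** Let $x$ be primitive at $\mathfrak p\notin S$. Put $u_0=1/(x_1x_2)$ if $\mathfrak p\mid\mathfrak c$, and $u_0=0$ otherwise. Then $y_0=(-1/x_2,0)+u_0x$ is integral, $\Delta(x,y_0)=1$, and
$$y=ny_0+(u-nu_0)x.$$
So $y$ is primitive exactly when $u-nu_0$ lies in $\mathcal O_\mathfrak p$ (if $\mathfrak p\nmid n$) or in $\mathcal O_\mathfrak p^\times$ (if $\mathfrak p\mid n$). The product of the factors of $\widehat\phi$ outside $S$ is therefore
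$$1_{(x_1,\mathfrak c)=1}\prod_{\mathfrak p\mid\mathfrak c}\psi_\mathfrak p\Big(\frac{\xi n}{x_1x_2}\Big)\prod_{\mathfrak p\notin S}\Big(1_{\mathcal O_\mathfrak p}(\xi)-\frac{1_{\mathfrak p\mid n}}p1_{\mathfrak p^{-1}\mathcal O_\mathfrak p}(\xi)\Big). \tag{11}$$
The last product is independent of $x$. It vanishes unless the prime-to-$S$ denominator $\mathfrak e$ of $\xi$ divides $n$, and its absolute value is at most $1/\mathrm N\mathfrak e$.

**Places in $S$.** The factor at the finite places of $S$ is bounded. For a fixed ideal $\mathfrak m$, it has period $\mathfrak m$ in $x_1$ and forces $\xi\in(\mathfrak{me})^{-1}$.

The archimedean factor is $P_y/P_x$ times a smooth function of $P_x^{-1/d}x$, $(P_xP_y)^{-1/d}n$ and $\xi^*=(P_y/P_x)^{1/d}\xi$. This function and its derivatives decay rapidly in $\xi^*$.

**The terms $\xi\ne0$.** Apply Poisson summation to $x_1$ modulo $\mathfrak{mc}$. By (9) and $\mathrm N\mathfrak c\asymp P_x$, the dual weights have total mass $O(1)$. By Weil's bound, the Kloosterman sums modulo $\mathfrak c$ that arise are $O(\mathrm N\mathfrak c^{1/2+\epsilon}\mathrm N(\xi n,\mathfrak c)^{1/2})$.

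By (9) and the divisor bound,
$$\sum_{x_2}\mathrm N(\xi n,\mathfrak c)^{1/2}\ll P_xM^\epsilon(1+|\xi^*|).$$
Using (9) once more, the total contribution of the terms $\xi\neq0$ to $R(n)$ is
$$\ll M^\epsilon P_x^{3/2}\,\frac{P_y}{P_x}\sum_{\mathfrak e\mid n}\frac1{\mathrm N\mathfrak e}\sum_{0\ne\xi\in(\mathfrak{me})^{-1}}(1+|\xi^*|)^{-d-1}\ll M^{2\epsilon}P_x^{3/2}.$$
If $P_x\le P_y$, this is $O(P_xP_yM^{-\eta/3})$, which is acceptable.

**The term $\xi=0$.** Its contribution to (10) is $\sum_{x,z}\vartheta_h(z)\widehat\phi(x,n(z);0)$. Since $P_xP_y=\prod P_i^{r_i}$, the summand is $P_y/P_x$ times a function as in Lemma 5, with blocks $x,z_i$ and
$$g_\mathfrak p=1_{\mathfrak p\nmid x}\,\vartheta_\mathfrak p(z)\,(1-p^{-1}1_{\mathfrak p\mid n(z)}).$$
Replacing the sums over the moving blocks by integrals gives exactly the main term $\mathcal M=e^{\langle-K,h\rangle}f_\Phi^w(h)$, with acceptable error. This proves the proposition when $P_x\le P_y$.

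Finally let $P_x>P_y$, so that $P_x\ge M^\eta$. Let $\mathcal M'$ be the main term in which $x$ is integrated as well. The argument above, with $x$ and $y$ exchanged, approximates (10) by $\mathcal M'$. Lemma 5 shows that both $\mathcal M$ and $\mathcal M'$ approximate the $\xi=0$ sum just considered. So (10) is also approximated by $\mathcal M$. ∎

## 7. Proposition 3: type N

Now $q$ is moving. Put $P=P_q\ge M^\eta$, so that $P^2=\prod P_i^{r_i}$. Only $n\in\mathcal O$ with $|n|\ll P^{2/d}$ occur.

Write $\mathbb E$ for $(\prod_iP_i)^{-1}$ times the sum over $z\in(\mathcal O\setminus\{0\})^I$ with $|z_i|\ll P_i^{1/d}$. Write $\mathbb E^*$ for the same expression restricted to non-square $n(z)$.

### 7.1. Local densities

Let $V_n=\{\Delta=n\}$, with gauge form $dq/d\Delta$. Let $\mathcal J(n)$ be the integral of the $S$-part of $\phi_h$ over $V_n(k_S)$. Since $\Delta$ is a submersion on $V^\circ$,
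$$\mathcal J(n)=P\,\sigma_\infty(P^{-2/d}n)\,\sigma_0(n),$$
where $\sigma_\infty$ is smooth and compactly supported, and $\sigma_0$ is bounded with a fixed period.

For $\mathfrak p\notin S$, counting nonzero solutions modulo $\mathfrak p$ gives the density
$$\sigma_\mathfrak p(n)=1+\Big(\frac n{\mathfrak p}\Big)\frac1p-\frac{1_{\mathfrak p\mid n}}{p^2}=(1-p^{-2})\Big(1-\Big(\frac n{\mathfrak p}\Big)\frac1p\Big)^{-1}. \tag{12}$$
For non-square $n$ put
$$\mathcal L(s,n)=\prod_{\mathfrak p\notin S}\Big(1-\Big(\frac n{\mathfrak p}\Big)p^{-s}\Big)^{-1},\qquad \mathfrak S(n)=\prod_{\mathfrak p\notin S}\sigma_\mathfrak p(n).$$
The function $\mathcal L(s,n)$ is entire, and $\mathfrak S(n)\ll\mathcal L(1,n)\ll M^\epsilon$.

Define $\iota$ on $V_n(\mathbb A)$ as in §3, with $n$ in place of $m$. Let $\mathfrak p\notin S$. If $v_\mathfrak p(n)$ is even, the local symbol is $1$ on primitive forms, since they represent units. If $v_\mathfrak p(n)$ is odd, take a non-square unit $u$. The measure-preserving map $q\mapsto(uq_1,q_2,q_3/u)$ changes the sign of the symbol, so its integral vanishes. At the places of $S$ the symbol is constant on the support of $\phi$. Hence
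$$R_0(n):=\int_{V_n(\mathbb A)}\phi_h\,(1+\iota)=(1+\iota_n)\mathcal J(n)\mathfrak S(n).$$
Here $\iota_n\in\{0,\pm1\}$ depends only on the square class of $n$. It vanishes outside the finitely many classes with even valuation at all $\mathfrak p\notin S$.

If $r_i$ is odd, then for any square class
$$\mathbb E\,1_{n(z)\text{ lies in that class}}\ll M^\epsilon P_i^{-1/2}. \tag{13}$$
Indeed, the other variables determine the squarefree part of the ideal $(z_i)$.

Write $\sigma_\mathfrak p=(1-p^{-3})(1+\lambda_\mathfrak p)$. Then $\lambda_\mathfrak p$ has period $\mathfrak p$ and mean zero, and $\lambda_\mathfrak p(n)=(\frac n{\mathfrak p})p^{-1}+O(p^{-2})$. Extend $\lambda$ multiplicatively to squarefree $\mathfrak l$ prime to $S$. Fix a smooth function $0\le W\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\mathfrak S_Q(n)=\prod_{\mathfrak p\notin S}(1-p^{-3})\sum_\mathfrak l\lambda_\mathfrak l(n)W(\mathrm N\mathfrak l/Q).$$
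Note that $\mathfrak S_Q(n)\ll Q^\epsilon$.

**Lemma 6.** *For $Q\ge1$ we have $\mathbb E^*|\mathfrak S(n(z))-\mathfrak S_Q(n(z))|\ll M^\epsilon Q^{-1/4}$.*

*Proof.* The series $\sum\lambda_\mathfrak l(n)\mathrm N\mathfrak l^{-s}$ equals $\mathcal L(1+s,n)$ times an Euler product that is holomorphic and uniformly bounded for $\operatorname{Re}s\ge-1/4$. By Mellin inversion, it suffices to show
$$\mathbb E^*|\mathcal L(s,n(z))|\ll M^\epsilon|s|^C\qquad(\operatorname{Re}s=3/4).$$

Replacing $n(z)$ by $m=\kappa\prod_{r_i\text{ odd}}z_i$ changes only Euler factors at primes dividing $n(z)$, which costs $M^\epsilon$. Each $m$ arises from $O(M^\epsilon)$ choices of the $z_i$ with $r_i$ odd. So with $Y=\prod_{r_i\text{ odd}}P_i$ it suffices to show
$$\sum_{|m|\ll Y^{1/d},\ m\text{ non-square}}|\mathcal L(s,m)|\ll Y^{1+\epsilon}|s|^C.$$

On $\operatorname{Re}s=0$, the convexity bound gives $\mathcal L(s,m)\ll Y^{1/2+\epsilon}(1+|s|)^C$. A contour shift to that line gives, for $\operatorname{Re}s=3/4$,
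$$\mathcal L(s,m)=\sum_{(\mathfrak b,S)=1}\Big(\frac m{\mathfrak b}\Big)\mathrm N\mathfrak b^{-s}\exp(-\mathrm N\mathfrak b/Y^{2/3})+O(Y^\epsilon|s|^C).$$

Sum the squared modulus of this series over all $m\in\mathcal O$ against a smooth majorant, and expand. The pairs with $\mathfrak{bb}'$ a square contribute $O(Y)$.

For the other pairs, the sum over $m$ is $O(\mathrm N(\mathfrak{bb}')^{1/2+\epsilon})$. This is the smoothed Pólya–Vinogradov inequality, which follows from Poisson summation, the bound for Gauss sums and (9). These pairs contribute $O((Y^{2/3})^{3/2+\epsilon})$. Cauchy–Schwarz completes the proof. ∎

### 7.2. Discriminants with a large square factor

**Lemma 7.** *Let $n$ be a non-square. Let $\mathfrak f$ be squarefree and prime to $S$, with $\mathfrak f^2\mid n$. Then*
$$R(n)=R_0(n)+O(PM^\epsilon\,\mathrm N\mathfrak f^{-\delta}).$$

*Proof.* The group $\mathbf G=\mathrm{PGL}_2$ acts on $V$ by $gq=\det(g)\,q\circ g^{-1}$, which is its adjoint representation. Non-scalar $2\times2$ matrices with the same characteristic polynomial are conjugate. So the action is transitive on $V_n(k)$ and on $V_n(\mathbb A)$. On $\mathbf G(k)\backslash\mathbf G(\mathbb A)$ define
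$$F(g)=\sum_{q\in V_n(k)}\phi_h(g^{-1}q),$$
so that $F(1)=R(n)$. Write $F=F^1+F^0$, where $F^1$ is the orthogonal projection onto the span of the characters $\chi\circ\det$.

*The projection.* The stabilizer of a rational form is the torus $k(\sqrt n)^\times/k^\times$, on which $\det$ is the norm. After unfolding, only the trivial character and the quadratic character of $k(\sqrt n)$ survive. The latter becomes $\iota$ on $V_n(\mathbb A)$. The torus and $\mathbf G$ both have Tamagawa number $2$. Hence $F^1(1)=R_0(n)$.

*A uniform bound.* Replace $\phi_h$ by any bounded function supported on $\{|q|\ll P^{1/d}\}\times\mathfrak e\widehat{\mathcal O}^3$, where $\mathfrak e$ is an integral ideal. We claim that the resulting sum is
$$\ll PM^\epsilon/\mathrm N\mathfrak e\quad\text{uniformly in }g. \tag{14}$$

By reduction theory we may take $g=\operatorname{diag}(u,1)g'$, with $u>0$ real and $g'$ in a fixed compact set. The contributing $q$ then have coordinates in $\mathfrak{em}^{-1}$ for a fixed $\mathfrak m$. Moreover $q_2$ and at least one of $q_1,q_3$ have size $O(P^{1/d})$.

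We have $4q_1q_3=q_2^2-n\ne0$. By (9) there are no solutions unless $\mathrm N\mathfrak e\ll P$, and in that case there are $O(P/\mathrm N\mathfrak e)$ choices of $q_2$. The divisor bound gives (14).

*A Hecke identity.* Let $\mathfrak p\mid\mathfrak f$, with uniformizer $\varpi$. Let $T_\mathfrak p$ be the Hecke operator of degree $p+1$. Let $\mathbf 1_j$ be the indicator function of $\varpi^jV(\mathcal O_\mathfrak p)$ on $V_n(k_\mathfrak p)$, and put $\chi_\mathfrak p=(\frac{n\varpi^{-2}}{\mathfrak p})$.

The neighbours of $q$ correspond to the lines modulo $\mathfrak p$. In a basis whose first vector spans the line, the neighbour is $(q_1/\varpi,q_2,\varpi q_3)$. It is divisible by $\varpi$ exactly when $\varpi^2\mid q_1$, $\varpi\mid q_2$ and $q_3$ is integral. The number of such lines is

- $0$ if $q$ is not integral;
- $1$ if $q$ is primitive (the double root modulo $\mathfrak p$, using $\mathfrak p^2\mid n$);
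- $1+\chi_\mathfrak p$ if $q/\varpi$ is primitive;
- $p+1$ if $\varpi^2\mid q$.

Therefore
$$\phi_\mathfrak p=\mathbf 1_0-\mathbf 1_1=(T_\mathfrak p-1-\chi_\mathfrak p)\mathbf 1_1-(p-\chi_\mathfrak p)\mathbf 1_2 .$$

On the $\mathbf G(\mathcal O_\mathfrak p)$-invariant $L^2$-functions orthogonal to the characters, $T_\mathfrak p$ has norm at most $2p^{3/4}$. For cusp forms this is the Gelbart–Jacquet bound [GJ], and the continuous spectrum is tempered. Insert the identity at each $\mathfrak p\mid\mathfrak f$ and use (14):
$$\|F^0\|_2\ll PM^\epsilon\prod_{\mathfrak p\mid\mathfrak f}\Big(\frac{2p^{3/4}+2}p+\frac{p+1}{p^2}\Big)\ll PM^{2\epsilon}\,\mathrm N\mathfrak f^{-1/4}.$$

*The pointwise bound.* The function $F^0$ is invariant under a fixed compact open subgroup at the finite places. Its first archimedean derivatives are those of $F$, and these are $O(PM^\epsilon)$ by (14). Averaging over a ball of radius $\rho\le1$ gives
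$$F^0(1)\ll PM^{2\epsilon}(\rho+\rho^{-3d/2}\mathrm N\mathfrak f^{-1/4}).$$
Take $\rho$ to be a small negative power of $\mathrm N\mathfrak f$. ∎

### 7.3. Almost all discriminants

**Lemma 8.** *There are $\delta_0,\delta_1\in(0,1)$ such that, for $Q=P^{\delta_0}$,*
$$\sum_{|n|\ll P^{2/d}}|R(n)-\mathcal J(n)\mathfrak S_Q(n)|\ll P^{3-\delta_1}.$$

*Proof.* We may assume that $P$ is large. Put $\mathrm e(u)=\exp(2\pi i\operatorname{Tr}u)$. The numbers $R(n)$ are the Fourier coefficients of
$$\Theta(\theta)=\sum_q\phi_h(q)\,\mathrm e(\theta\Delta(q)),\qquad\theta\in k_\infty/\mathfrak d^{-1}.$$

Write the annihilator of $\gamma\in k/\mathfrak d^{-1}$ as $\mathfrak l_0\mathfrak l$, with $\mathfrak l_0$ supported on $S$ and $\mathfrak l$ prime to $S$. The major arcs consist of the points $\gamma+\theta'$ with
$$\mathrm N\mathfrak l_0\le Q,\qquad \mathrm N\mathfrak l\le2Q,\qquad|\theta'|\le QP^{-2/d}.$$
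For small $\delta_0$ they are disjoint, and their total measure is $O(Q^CP^{-2})$. Let $\Upsilon$ equal $W(\mathrm N\mathfrak l/Q)$ on the arc around $\gamma$, and $0$ outside the major arcs.

*Major arcs.* Apply Lemma 5 with the single block $q$. It replaces $\Theta(\gamma+\theta')$ by the corresponding adelic integral, with error $O(Q^CP^{3-\delta})$. That integral is the product of $P^3\widehat\sigma_\infty(P^{2/d}\theta')$ and the Fourier transforms at $\gamma$ of $\sigma_0$ and of all the $\sigma_\mathfrak p$.

The function $\widehat\sigma_\infty$ decays rapidly, and $\sigma_0$ has fixed period. The non-constant Fourier modes of $\sigma_\mathfrak p$ sum to $(1-p^{-3})\lambda_\mathfrak p$. By Fourier inversion, the $n$-th coefficient of $\Upsilon\Theta$ is
$$\mathcal J(n)\mathfrak S_Q(n)+O(PQ^{-1}+Q^CP^{1-\delta}).$$
This error is acceptable for small $\delta_0$.

*Minor arcs.* We use Weyl's inequality in the following form. Suppose the exponential sum of a real quadratic polynomial over a cube of side $Y$ in $\mathbb Z^d$ has modulus at least $\rho Y^d$, where $0<\rho<1/2$. Then there is an integer $1\le l\ll\rho^{-C}$ such that $l$ times each quadratic coefficient is within $O(\rho^{-C}Y^{-2})$ of an integer.

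Apply this in an integral basis of $\mathcal O$ containing $1$. Wherever $\Upsilon(\theta)\ne1$, it gives
$$\sum_{q_2}\mathrm e(\theta q_2^2+\theta''q_2)\ll PQ^{-\delta} \tag{15}$$
uniformly in $\theta''$, where $q_2$ runs over a cube of side $\asymp P^{1/d}$.

Remove the primitivity condition by Möbius inversion. This writes $\Theta=\sum_\mathfrak e\mu(\mathfrak e)\Theta_\mathfrak e$, where $\mathfrak e$ is prime to $S$, $\mathrm N\mathfrak e\ll P$, and $\Theta_\mathfrak e$ is the sum over the $q$ divisible by $\mathfrak e$.

The equation $q_1q_3=q_1'q_3'$ has $O(P^{2+\epsilon}\mathrm N\mathfrak e^{-2})$ solutions in $\mathfrak e$ of size $O(P^{1/d})$. Summing trivially over $q_2$ gives $\|\Theta_\mathfrak e\|_2\ll P^{2+\epsilon}\mathrm N\mathfrak e^{-2}$.

For a second bound, expand the smooth weight, the weight at the finite places of $S$, and the condition $\mathfrak e\mid q$ in additive characters. The coefficients have total mass $O(1)$. This separates $q_2$ from $(q_1,q_3)$, so (15) gives $\|(1-\Upsilon)\Theta_\mathfrak e\|_2\ll P^{2+\epsilon}Q^{-\delta}$. Hence
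$$\|(1-\Upsilon)\Theta\|_2\ll P^{2+\epsilon}\sum_\mathfrak e\min(Q^{-\delta},\mathrm N\mathfrak e^{-2})\ll P^{2+\epsilon}Q^{-\delta/2}.$$
Parseval's identity and Cauchy–Schwarz over the $O(P^2)$ values of $n$ complete the proof. ∎

### 7.4. Combining the two estimates

We claim that
$$\mathbb E^*|R(n(z))-R_0(n(z))|\ll PM^{-\delta}. \tag{16}$$
Put $P_+=\prod_{r_i>0}P_i$.

**Suppose $P_+<P^{2-\delta_1/2}$.** Since $P^2=\prod P_i^{r_i}$, some $i$ with $r_i\ge2$ has $P_i\gg M^\delta$. Let $\mathfrak f$ be the product of the primes outside $S$ dividing $z_i$. Then $\mathfrak f^2\mid n(z)$.

By Rankin's trick, each $\mathfrak f$ arises from $O(M^\epsilon)$ values of $z_i$. So the $z$ with $\mathrm N\mathfrak f\le P_i^{1/2}$ have $\mathbb E$-mass $O(M^\epsilon P_i^{-1/2})$. For these $z$ use the bounds $R,R_0\ll PM^\epsilon$. For all other $z$ use Lemma 7. This gives (16).

**Suppose $P_+\ge P^{2-\delta_1/2}$.** Take $Q=P^{\delta_0}$. The divisor bound and Lemma 8 give
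$$\mathbb E|R-\mathcal J\mathfrak S_Q|\ll M^\epsilon P^{3-\delta_1}/P_+\ll M^\epsilon P^{1-\delta_1/2}.$$
Lemma 6 allows us to replace $\mathfrak S_Q$ by $\mathfrak S$. Finally,
$$\prod_{r_i=1}P_i\gg P_+^2/P^2\ge P,$$
so some $i$ with $r_i=1$ has $P_i\gg M^\delta$. By (13), the term $\iota_n\mathcal J\mathfrak S$ is negligible. This proves (16).

### 7.5. Summing over the moving variables

By (16) we may replace $R$ by $R_0$ in (10). Let $z''$ denote the moving $z_i$.

**The even case.** Here $m$ is frozen. So are the non-square condition and the value $\iota_{n(z)}=\iota_m$. By (12),
$$\mathfrak S(n(z))=\mathfrak S(m)\prod_{\mathfrak p\notin S,\ \mathfrak p\mid n(z)}\Big(1-\Big(\frac m{\mathfrak p}\Big)\frac1p\Big).$$
Take out the frozen factor $(1+\iota_m)\mathfrak S(m)\ll M^\epsilon$, and apply Lemma 5 with
$$g_\mathfrak p=\vartheta_\mathfrak p(z)\Big(1-1_{\mathfrak p\mid n(z)}\Big(\frac m{\mathfrak p}\Big)\frac1p\Big).$$
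This replaces the sum over $z''$ by an integral, with acceptable total error. Comparing local factors shows that the result is $\int\Phi(e^{-h}t)\,d\mu_\zeta$.

**The remaining case.** Now some moving $z_i$ has $r_i$ odd. Let $Q$ be a sufficiently small power of $M$. By Lemma 6 and (13), we may replace $R_0$ by $\mathcal J\mathfrak S_Q$ and drop the non-square condition.

For each of the $O(Q)$ terms of $\mathfrak S_Q$, apply Lemma 5 with $g_\mathfrak p=\vartheta_\mathfrak p$ and with $\lambda_\mathfrak l(n(z))$ included in $g_0$. This replaces the sum over $z''$ by an integral.

Multiplying $z_i$ by a non-square unit at $\mathfrak p$ preserves $\vartheta_\mathfrak p$ and changes the sign of $(\frac{n(z)}{\mathfrak p})$. Therefore, uniformly in the frozen variables,
$$\int\vartheta_\mathfrak p(z)\lambda_\mathfrak p(n(z))\,dz''\ll p^{-2},\qquad 0\le\int\vartheta_\mathfrak p(z)\,dz''\le1.$$
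So after integration the series over $\mathfrak l$ converges absolutely, and removing the cutoff $W$ changes it by $O(Q^{-1/2})$. The completed series is
$$\prod_{\mathfrak p\notin S}\int\vartheta_\mathfrak p(z)\sigma_\mathfrak p(n(z))\,dz''.$$
Together with the integral over the places of $S$, this gives $\int\Phi(e^{-h}t)\,d\mu_\zeta$.

This completes the proof of Proposition 3, and hence of Theorem 1. ∎
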